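# No moduli space of polarized abelian sixfolds is uniruled

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for every polarization type $(1,d_2,\dots,d_6)$ the moduli space of complex abelian sixfolds of that type carries a nonzero bicanonical form. Hence no quotient of the Siegel space of degree six by an arithmetic subgroup of $\mathrm{Sp}_{12}(\mathbf Q)$ is uniruled. The moduli space is of general type as soon as $d_6>36$. The argument for the last statement also gives explicit bounds for polarizations of type $(1,\dots,1,p)$ in dimensions three, four and five.

&nbsp;

One can write down the general abelian variety with a given type of polarization in terms of free parameters only if the corresponding moduli space is unirational. Gross and Popescu [GP] showed that this happens for abelian surfaces of type $(1,11)$, even with a level structure, and the principally polarized moduli spaces $\mathcal A_g$ are unirational for $g\le5$. Here we show that in dimension six it happens for no polarization at all, and we determine the Kodaira dimension outside an explicit finite set of types.

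Let $D=(d_1,\dots,d_g)$ with $d_1\mid\cdots\mid d_g$, and write $\mathcal A_D$ for the moduli space of complex abelian varieties with a polarization of type $D$. Dividing $D$ by $d_1$ does not change this space. Plurigenera and Kodaira dimension refer to a smooth projective model.

**Theorem 0.1.** *Let $D=(1,d_2,\dots,d_6)$ be any polarization type.*

1) *$\mathcal A_D$ has a nonzero bicanonical form. In particular, it is not uniruled.*

2) *$\mathcal A_D$ is of general type if $d_6>36$, and also if $d_6\ge 23$ is squarefree.*

Both conclusions pass to finite covers, and thus to moduli spaces with level structure. An arithmetic subgroup of $\mathrm{Sp}_{12}(\mathbf Q)$ preserves a lattice, so 1) holds for every such group. Part 1) is sharp in two ways: it fails in all smaller dimensions, and Wang [Wa] has recently shown that $\mathcal A_6$ has Kodaira dimension zero. We do not determine the exact Kodaira dimension for all of the finitely many types left out in 2).

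For principal polarizations, Tai, Freitag and Mumford proved general type for $g\ge7$ ([Ta1], [Fr], [Mu2]). Dittmann, Salvati Manni and Scheithauer [DSS] found a bicanonical form on $\mathcal A_6$, which is the principal case of 1). For arbitrary polarizations, general type was proved by Tai for $g\ge16$ [Ta2] and by Horinaga and Maeda for $g=12$ [HoM]. Tai also treats $g\geq8$ when all $d_a$ are odd sums of two squares, and Schellhammer [Sche] treats $g\ge3$ in the presence of a full level structure. In the opposite direction, Kanev [Ka] proved unirationality for the types $(1,1,d)$, $d\le4$. The case of surfaces has a large literature; see [Gri], [HS1], [Sa], [Er] and the survey [HS2]. We obtain the following counterpart of the general type results for surfaces.

**Theorem 0.2.** *Let $p$ be a prime. The moduli space of $(1,\dots,1,p)$-polarized abelian varieties of dimension $g$ is of general type if $g=3$ and $p\ge107$, if $g=4$ and $p\ge83$, or if $g=5$ and $p\ge53$.*

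The form of [DSS] is a harmonic theta series of the Leech lattice, shown to be nonzero by a computer calculation. We replace the lattice by a chain of lattices in the sense of Böcherer and Schulze-Pillot [BSP], obtained by multiplying the Leech lattice by Hurwitz quaternions. Two difficulties arise. Infinitely many theta series must be shown not to vanish, and the order of vanishing must be controlled at degenerations of every toric rank. Both are dealt with in Section 2. Section 3 extends Tai's dimension count [Ta1] to degenerations of every rank, and Section 4 applies it in lower dimensions.

## 1 Preliminaries

We collect what we need about paramodular groups, pluricanonical forms and the Leech lattice. General references are [Fr], [BSP] and [CS].

Give $\mathbf Q^{2g}$ its standard symplectic form, regard $D$ as a diagonal matrix, and put $H=\mathbf Z^g\oplus D\mathbf Z^g$. Then $H$ is contained in its dual $H^\#$, and is an orthogonal sum of planes $H_1,\dots,H_g$ of types $d_1,\dots,d_g$. We have $\mathcal A_D=\Gamma\backslash\mathfrak H_g$, where $\Gamma=\mathrm{Sp}(H)$. A translation $Z\mapsto Z+B$ lies in $\Gamma$ exactly when $d_aB_{ab}\in\mathbf Z$ for all $a\le b$.

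Fix a prime $p$, and let $\nu_a$ be the exponent of $p$ in $d_a$. We use two ways of changing $H$ at $p$.

* *Folding.* If $\nu=\nu_g\ge2$, replace $H\otimes\mathbf Z_p$ by $(H+p^{\nu-1}H^\#)\otimes\mathbf Z_p$. The exponents equal to $\nu$ drop by two, and $\Gamma$ can only grow.
* *Dualizing.* If $\nu_g\le1$, replace $H\otimes\mathbf Z_p$ by $pH^\#\otimes\mathbf Z_p$ and divide the form by $p$. Each $\nu_a$ becomes $1-\nu_a$, and $\Gamma$ is unchanged.

These operations lead from any type to a *reduced* one, in which $d_g$ is squarefree and each prime divides at most $g/2$ of the $d_a$. When $d_g$ is squarefree, $\Gamma$ is transitive on rational Lagrangian subspaces ([BSP], §2).

By a *direction* we mean an endomorphism $N$ conjugate under $\mathrm{Sp}_{2g}(\mathbf Q)$ to $\left(\begin{smallmatrix}0&B\\0&0\end{smallmatrix}\right)$, with $B\neq0$ symmetric and positive semidefinite. It is *integral* if $1+N\in\Gamma$. Let $F$ be a modular form of weight $k$. Conjugate $N$ into the above shape, transform $F$ accordingly, and expand $F=\sum a(T)e^{2\pi i\operatorname{tr}TZ}$. Set
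$$\operatorname{ord}_NF=\min\{\operatorname{tr}TB\mid a(T)\ne0\}.$$
This does not depend on the conjugation, since it measures the exponential decay of $\det(\operatorname{Im}Z)^{k/2}|F|$ along a general ray $\exp(iyN)Z$.

The next lemma is a form of the Reid–Tai inequality; compare [Ta1]. Braces denote fractional parts.

**Lemma 1.1.** *Let $g\ge3$, and let $x_1,\dots,x_g\in\mathbf Q/\mathbf Z$ be such that the $2g$ numbers $e^{\pm2\pi ix_a}$ are the roots of a rational polynomial. Suppose that*
$$A=\sum_{a\le b}\{x_a+x_b\}<1.$$
*Then, up to order and up to adding $\frac12$ to every $x_a$, either $x=0$, or $x=(\frac16,0,\dots,0)$ and $g\le4$.*

*Proof:* Suppose some $x_a$ has order $n$ with $\varphi(n)=2h\ge4$. Then $h$ of the $x_a$ have order $n$, with no two equal or opposite. Their sums are nonzero multiples of $1/n'$, where $n'=n/\gcd(n,2)$, and for fixed $a$ the sums $x_a+x_b$ are distinct. Hence
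$$A\ge \frac{h(h^2+h+2)}{4n'}.$$
For $h=3,4,5,6$ we have $n'\le9,15,11,21$, and always $n'\le2h^2$. So $A\ge1$ if $h\ge3$. For $h=2$, that is $n=5,8,10,12$, one checks $A\ge1$ directly.

Thus all orders divide 4 or 6. If $2x_a\neq0$ then $\{2x_a\}\ge\frac13$, so some $2x_a$ vanishes, and we may assume $x_1=0$. Each nonzero $x_a$ now contributes $\{x_a\}+\{2x_a\}\ge\frac12$. So there is at most one, say $x$, and $A=\{2x\}+(g-1)\{x\}$. The claim follows. ∎

**Proposition 1.2.** *Let $g\ge3$. There is a finite set $\mathcal N$ of integral directions with the following properties.*

1) *If $F$ has weight $(g+1)m$ and $\operatorname{ord}_NF\ge m$ for all $N\in\mathcal N$, then $F(dZ)^m$ is a regular $m$-canonical form on a smooth projective model of $\mathcal A_D$.*

2) *If some $F\ne0$ of weight $k$ has $\operatorname{ord}_NF>k/(g+1)$ for all $N\in\mathcal N$, then $\mathcal A_D$ is of general type.*

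*Proof:* Fix a smooth projective model. Outside a divisor it is an open subset of $\mathcal A_D$ over which $\mathfrak H_g$ is an unramified covering, and there $F(dZ)^m$ is regular. Each component of this divisor will contribute at most one element to $\mathcal N$.

Take coordinates $(t,y)$ at a general point of a component $\{t=0\}$. Let $\gamma\in\Gamma$ be the local monodromy, defined up to sign. By the monodromy theorem and the nilpotent orbit theorem [Schm], $\gamma=\gamma_s\exp N$, where $\gamma_s$ has finite order $l$ and commutes with $N$, and $N$ is zero or a direction. Moreover, after conjugation the period map has the form
$$Z=\frac{\log t}{2\pi i}B+Z_0(u,y),\qquad u^l=t,$$
with $Z_0$ holomorphic and $Z_0(e^{2\pi i/l}u,y)=\gamma_sZ_0(u,y)$ in the Lagrangian Grassmannian. On the tangent space at the fixed point $Z_0(0,y)$, the eigenvalues of $\gamma_s$ are $e^{2\pi i(x_a+x_b)}$, $a\le b$, where the $e^{\pm2\pi ix_a}$ are the eigenvalues of $\gamma$.

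The derivatives $t\,\partial Z/\partial t$ and $\partial Z/\partial y_c$ are holomorphic equivariant vector fields along $Z_0$. In coordinates which diagonalize $\gamma_s$, their $(a,b)$-components are therefore $O(|t|^{\{x_a+x_b\}})$. Taking the determinant, we get
$$F(dZ)^m=O\bigl(|t|^{\operatorname{ord}_NF+mA-m}\bigr)(dt\wedge dy)^m,$$
where $\operatorname{ord}_0F=0$. So the form is regular if $A\ge1$. It is also regular if $N$ is nonzero and integral, once we put $N$ in $\mathcal N$. If $\gamma=\pm1$, the period map extends and there is nothing to prove.

By Lemma 1.1, the only other case is that $g\le4$ and $\pm\gamma$ has characteristic polynomial $(X^2-X+1)(X-1)^{2g-2}$. The two factors have resultant one. Hence $H$ splits orthogonally as $H'\oplus H''$, with $H'$ of rank two, and $N$ preserves $H$. We may thus assume $N=0$. In adapted coordinates $Z=\left(\begin{smallmatrix}\tau&z\\z^t&\tau'\end{smallmatrix}\right)$ we have $z=O(|t|^{1/6})$.

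Put a primitive integral direction of $H'$ in $\mathcal N$. Let $n$ be the order of vanishing of $F$ along $z=0$. As functions of $\tau$, the Taylor coefficients of degree $n$ are modular forms of weight $(g+1)m+n$ for $\mathrm{Sp}(H')\cong\mathrm{SL}_2(\mathbf Z)$, and they vanish to order at least $m$ at the cusp. So $n\ge12m-(g+1)m>6m$. Then $F=O(|t|^m)$, which proves 1). (A similar automatic extension occurs along elliptic tails in [HaM].)

For 2), apply 1) to the products $F^nG$, where $G$ runs over all forms of weight $\varepsilon n$, for a small rational $\varepsilon>0$ and sufficiently divisible $n$. ∎

Let $\Lambda$ be the Leech lattice, the even unimodular lattice of rank 24 with minimal norm $(x,x)=4$. We recall the following facts from [CS], Chapters 10 and 11.

The order of $Co_0=\operatorname{Aut}\Lambda$ is $2^{22}3^95^47^2\cdot11\cdot13\cdot23$. Given a vector of norm 8, the vectors of norm 8 congruent to it modulo $2\Lambda$ form a *frame* of 24 orthogonal pairs $\pm f$. The group $Co_0$ is transitive on frames, with stabilizer $2^{12}{:}M_{24}$. In the coordinates given by a frame, $\Lambda\subset8^{-1/2}\mathbf Z^{24}$. Omitting the factor $8^{-1/2}$, the minimal vectors having a coordinate $\pm2$ are the vectors $(\pm2^8,0^{16})$ supported on an octad, with an even number of minus signs. The group $2^{12}$ is transitive on those with given support. Five coordinates lie in a unique octad, and $M_{24}$ is transitive both on five-element sets and on six-element subsets of octads.

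We write $\mathsf D_n(2)$ and $\mathsf E_6(2)$ for the root lattices rescaled to have minimum 4. For $n\ge4$, a sublattice $\mathsf D_n(2)\subset\Lambda$ is generated by the vectors $\frac12(f_a\pm f_b)$, where $f_1,\dots,f_n$ are orthogonal of norm 8. These $f_a$ belong to one frame.

**Lemma 1.3.** *$Co_0$ is transitive on the sublattices $\mathsf E_6(2)\subset\Lambda$. Every $\mathsf D_4(2)\subset\Lambda$ is a primitive sublattice of one of them.*

*Proof:* An $\mathsf E_6(2)$ is the same as a lattice generated by a $\mathsf D_5(2)$ and a minimal vector whose five corresponding coordinates are $\pm2$. Both claims follow from the facts above, since $\mathsf D_4$ has no proper even overlattice. ∎

Finally, let $\mathcal O\subset\mathbf H$ be the ring of Hurwitz quaternions. Its one-sided ideals are principal, and every quaternion is within squared distance $\frac12$ of $\mathcal O$. The ideal $\mathfrak p=(1+\mathbf i)\mathcal O$ is two-sided, with $\mathfrak p^2=2\mathcal O$ and $\mathcal O/\mathfrak p=\mathbf F_4$. It is the dual of $\mathcal O$ for the form $\operatorname{Re}(x\bar y)$. The 24 units of $\mathcal O$ form a root system $\mathsf D_4$ and represent all units modulo $2\mathcal O$. The Leech lattice is a left $\mathcal O$-module in such a way that $(\beta x,y)=(x,\bar\beta y)$; see [Wi].

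## 2 Moduli of polarized abelian sixfolds

In this section $g=6$. By Proposition 1.2, part 1) of Theorem 0.1 is a consequence of the following statement.

**Theorem 2.1.** *For every type $D$ there is a nonzero cusp form $F$ of weight 14 for $\Gamma$, with $\operatorname{ord}_NF\ge2$ for every integral direction $N$.*

Such a form also serves for any smaller paramodular group. We may therefore assume that $D$ is reduced:
$$D=(1,1,1,d_4,d_5,d_6),\qquad d_6\text{ squarefree}.$$
Choose $\alpha\in\mathcal O$ of norm $d_6$, and write $\alpha\mathcal O+d_a\mathcal O=\alpha_a\mathcal O$. Then $\alpha_a$ has norm $d_a$, and $\alpha_b\in\alpha_a\mathcal O$ for $a\le b$. Put $L_a=\alpha_a\Lambda$. This is a copy of $\Lambda$ with the form multiplied by $d_a$, and $L_1\supset\cdots\supset L_6$.

Let $\mathcal P$ be the space of polynomials $P$ in $v=(v_1,\dots,v_6)\in(\Lambda\otimes\mathbf C)^6$ which are pluriharmonic and satisfy $P(vA)=\det(A)^2P(v)$ for all $6\times6$ matrices $A$. Any polynomial in the linear forms $(v_a,y)$, with $y$ in a fixed totally isotropic subspace, is pluriharmonic. Let $G(v)$ denote the Gram matrix of $v$, and set
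$$\theta_P(Z)=\sum_{v\in L_1\times\cdots\times L_6}P(v)\,e^{\pi i\operatorname{tr}G(v)Z},\qquad P\in\mathcal P.$$
Only linearly independent $v$ contribute. Without the coefficient $P$, these are paramodular theta series as in [BSP], §5.

**Lemma 2.2.** *$\theta_P$ is a cusp form of weight 14 for $\Gamma$.*

*Proof:* Since $(v_a,v_a)\in2d_a\mathbf Z$ and $(v_a,v_b)\in d_a\mathbf Z$ for $a\le b$, the series is invariant under the group $U$ of translations in $\Gamma$. The dual of $\prod L_a$ is $\prod d_a^{-1}L_a$, and its covolume is $\det D^{12}$. So Poisson summation gives
$$\theta_P\bigl(-(DZD)^{-1}\bigr)=\det(DZ)^{14}\,\theta_P(Z).$$
This is invariance under $J=\left(\begin{smallmatrix}0&-D^{-1}\\D&0\end{smallmatrix}\right)\in\Gamma$. Also, $\theta_P$ is a finite sum of harmonic theta series with rational characteristics, and hence is modular for a principal congruence subgroup ([Mu3], Chapter II, §7). It is therefore enough to see that, for each $p$, the $p$-adic closures of $U$ and $JUJ^{-1}$ generate $\mathrm{Sp}(H\otimes\mathbf Z_p)$.

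Work over $\mathbf Z_p$. The diagonal translations and their conjugates by $J$ generate the groups $\mathrm{SL}(H_a)$. Conjugating the off-diagonal translations by these groups gives all the maps
$$w\longmapsto w+d_a^{-1}\bigl(\langle w,x\rangle y+\langle w,y\rangle x\bigr),\qquad x\in H_a,\quad y\in H_b,\quad a<b.$$
Consider the image of a basis of $H_1$ under an isometry. The first vector has a primitive component in some $H_b$ with $d_b/d_1$ a unit. Using the maps above we make its $H_1$-component primitive and clear its other components. Keeping it fixed, we then clear the components of the second vector outside $H_1$. After applying an element of $\mathrm{SL}(H_1)$, we conclude by induction on the number of planes.

Cuspidality follows because $\Gamma$ is transitive on rational Lagrangians. ∎

The next lemma is a statement about minima of Hermitian tensor products, proved by the usual inequality of means; compare [CN].

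**Lemma 2.3.** *We have $\operatorname{ord}_N\theta_P\ge2$ for every integral direction $N$. If $D$ is principal and $N$ has rank at least two, the inequality is strict.*

*Proof:* After conjugating in $\Gamma$, we may assume that $1+N$ is translation by $B$. For independent $v_a=\alpha_aw_a$, the number $n=\operatorname{tr}G(v)B$ is a positive even integer, and we must show $n\ge4$. We have
$$n=\sum_{a,b}(w_a,C_{ab}w_b),\qquad C_{ab}=B_{ab}\bar\alpha_a\alpha_b\in\mathcal O.$$
The matrix $C$ is Hermitian and positive semidefinite. After a change of basis over $\mathcal O$ we may discard its kernel. So assume that $C$ is definite of size $r$, and let $t\geq 1$ be the dimension of the $\mathbf H$-span of $w_1,\dots,w_r$.

If $t=1$, then $w_a=c_au$ with $c_a\in\mathcal O$ and $u\in\Lambda$. Hence $n=(\bar c^{\,t}Cc)(u,u)\ge4$.

In general, define $h(x,y)\in\mathbf H$ by $(x,\beta y)=\operatorname{Re}(h(x,y)\bar\beta)$. On $\Lambda$ this Hermitian form takes values in $\mathfrak p$. Let $W=(h(w_a,w_b))$. As a real operator on $\mathbf H^r$, the product $WC$ has trace $4n$. It has $4t$ positive eigenvalues, and the others are zero. Since $\frac12(WC)^2$ preserves $\mathcal O^r$, the geometric mean of the positive eigenvalues is at least $\sqrt2$. Thus $n\ge t\sqrt2$, and $n>2$ when $t\ge2$.

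If $D$ is principal, we may take $B$ to be an integral definite $r\times r$ block. Then $n\ge4r/\gamma_r$, where $\gamma_r$ is Hermite's constant, and $\gamma_r<r$ for $r\ge2$. ∎

It remains to find a $P$ with $\theta_P\ne0$. We use two kinds of polynomials. The first rests on the fact that the Gram determinant becomes harmonic modulo $19=24-6+1$. Congruences of this sort are familiar from the study of the theta operator; see [BKN]. If $M\subset\Lambda$ has rank six, we write $P(M)$ for the value of $P$ on any basis of $M$.

**Lemma 2.4.** *There is a $Co_0$-invariant $P_0\in\mathcal P$ such that $P_0(M)\ne0$ whenever $19\nmid\det M$.*

*Proof:* Let $e_1,\dots,e_{24}$ be the orthonormal basis given by a frame. For a set $S$ of six coordinates, let $v_S$ be the corresponding minor of $v$, and put $m(S)=|S\setminus\{1,\dots,6\}|$. Given an injection $\iota:\{1,\dots,6\}\to\{7,\dots,24\}$ and six signs, the vectors $y_b=e_b\pm ie_{\iota(b)}$ span a totally isotropic subspace. So $\det((v_a,y_b))^2\in\mathcal P$. Averaging over the signs and then over $\iota$ gives
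$$Q(v)=\sum_S(-1)^{m(S)}\binom{18}{m(S)}^{-1}v_S^2\ \in\mathcal P.$$
For $v\in\Lambda^6$ we have $v_S^2\in8^{-6}\mathbf Z$, and $\binom{18}{m}\equiv(-1)^m\pmod{19}$. By the Cauchy–Binet formula,
$$Q(v)\equiv\det G(v)\pmod{19}.$$
Since 19 does not divide the order of $Co_0$, the sum of all $Co_0$-translates of $Q$ has the required property. ∎

For the second kind, let $\kappa=\kappa_1\mathbf i+\kappa_2\mathbf j+\kappa_3\mathbf k$ be a nonzero element of $\mathbf H\otimes\mathbf C$ with $\sum\kappa_c^2=0$. Put
$$P_\kappa(v)=\det\bigl((\kappa v_a,v_b)\bigr).$$
Since $\bar\kappa\kappa=0$, the image of $\kappa$ is totally isotropic, so $P_\kappa\in\mathcal P$. For $\gamma=\gamma_0+\gamma_1\mathbf i+\gamma_2\mathbf j+\gamma_3\mathbf k$, write $\kappa\cdot\gamma=\sum_{c=1}^3\kappa_c\gamma_c$.

**Lemma 2.5.** *$P_\kappa(v)=0$ if the $\mathbf H$-span of the $v_a$ has dimension at most two. Moreover, for $u_a\in\Lambda\otimes\mathbf R$ and $\beta_a\in\mathbf H$,*
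$$P_\kappa(u_1,u_2,u_3,\beta_1u_1,\beta_2u_2,\beta_3u_3)=\Delta(u)\prod_{a=1}^3(\kappa\cdot\beta_a)^2,$$
*where $\Delta(u)\ge0$ depends only on the $u_a$, and is positive if they are independent over $\mathbf H$.*

*Proof:* The form $(\kappa x,y)$ is alternating, with radical $\ker\kappa$. Modulo this radical, a complexified line $\mathbf Hu$ is a nondegenerate plane. This gives the first claim.

We have $(\kappa u,\beta u)=(\kappa\cdot\beta)(u,u)$. If some $\kappa\cdot\beta_a$ vanishes, then $u_a$ and $\beta_au_a$ are dependent modulo the radical, and both sides are zero. Otherwise these two vectors span $\mathbf Hu_a$ modulo the radical. Then the left side does not change when the $u_a$ are replaced by their Gram–Schmidt orthogonalizations $u_a'$ over $\mathbf H$. The formula follows, with $\Delta=\prod(u_a',u_a')^2$. ∎

The prime 2 needs one more observation. Let $L=\mathfrak p\Lambda$. The frame of a vector of norm 8 in $L$ is contained in $L$. It is stable under $\mathbf i,\mathbf j,\mathbf k$, since these units are congruent to 1 modulo $\mathfrak p$. So it is a union of six *columns* $\{\pm f_a,\pm\mathbf if_a,\pm\mathbf jf_a,\pm\mathbf kf_a\}$. Any two columns form an octad, because $\frac14(1+\mathbf i+\mathbf j+\mathbf k)(f_a+f_b)\in\Lambda$. Call four orthogonal vectors of this frame a *tetrad* if half their sum lies in $L$.

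**Lemma 2.6.** *A tetrad either lies in one column, or has the form $\{f,\pm\epsilon f,f',\pm\epsilon f'\}$, with $f,f'$ in different columns and $\epsilon\in\{\mathbf i,\mathbf j,\mathbf k\}$.*

*Proof:* Write $x=\frac12\sum x_af_a$ with $x_a\in\mathbf H$. A nonzero $x\in L$ has $\sum|x_a|^2\ge4$. Since $L$ contains $\mathcal Of_a$ and $\frac12\mathfrak p(f_a-f_b)$, it contains
$$L'=\Bigl\{x\ \Big|\ x_a\in\mathfrak p\text{ for all }a,\ \ \sum x_a\in2\mathcal O\Bigr\}.$$
Suppose $x\in L$ has all its coordinates in $\mathcal O$, and let $n(x)$ be the number of them outside $\mathfrak p$. If $n(x)>0$, then modulo $L'$ we can make these coordinates units and the others zero. Hence $n(x)\ge4$. If $n(x)=0$, then $x\in L'$, since otherwise $x$ reduces to a vector with a single nonzero coordinate, of norm 2.

The lattice $L$ is self-dual for the form $\sum\operatorname{Re}(x_a\bar y_a)$. Pairing with $L'$ shows that the coordinates of any $y\in L$ lie in $\mathfrak p^{-1}$ and are congruent to one another modulo $\mathcal O$. For some $y$ they do not lie in $\mathcal O$, since otherwise $L$ would contain $(1+\mathbf i,0,\dots,0)$. Multiplying this $y$ by a suitable generator of $\mathfrak p$, we get $z\in L$ with all $z_a\equiv1\pmod{\mathfrak p}$.

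Now let $x$ be half the sum of a tetrad. Modulo $\mathfrak p$, the coordinate $x_a$ is the parity of the number of its vectors in column $a$. If $n(x)>0$, then $n(x)=4$ and $n(x-z)=2$, which is impossible. So the tetrad meets each column evenly, and $x\in L'$. A pair $\{f,\pm\epsilon f\}$ contributes the class of $1+\epsilon$ in $\mathfrak p/2\mathcal O$. These three classes are distinct, and the lemma follows. ∎

*Proof of Theorem 2.1:* By Lemmas 2.2 and 2.3, it suffices to find a nonzero Fourier coefficient of some $\theta_P$.

The group $\mathcal O/\alpha\mathcal O$ has order $d_6^2$ and is killed by the squarefree number $d_6$, so it is $(\mathbf Z/d_6)^2$. Fix a minimal vector $u\in\Lambda$. It follows that $\mathcal Ou\cong\mathsf D_4(2)$ has a basis $v_2,v_3,v_5,v_6$ with
$$v_5,v_6\in\alpha\mathcal Ou\subset L_6.$$
We distinguish three cases.

*Case $d_4=1$.* By Lemma 1.3 we can complete these four vectors to a basis $v$ of a sublattice $M\cong\mathsf E_6(2)$. Then $v\in\prod L_a$. Every $v'$ with $G(v')=G(v)$ is a basis of a $Co_0$-translate of $M$. So the coefficient of $\theta_{P_0}$ at $G(v)$ is a positive multiple of $P_0(M)$, which is nonzero by Lemma 2.4.

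*Case $d_4=2$.* Here $L_4=L$ and $\alpha\in\mathfrak p$. Let $f=(1+\mathbf i)u$, and choose $f'$ in another column of its frame. Let $M\cong\mathsf D_6(2)$ be the lattice given by the three pairs
$$\{f,\mathbf if\},\qquad\{\mathbf jf,\mathbf kf\},\qquad\{f',\mathbf if'\}.$$
The first two pairs give $\frac12\mathfrak pf=\mathcal Ou$. The vectors $v_1=\frac12(f+f')$ and $v_4=(1+\mathbf i)v_1$ complete our four vectors to a basis $v\in\prod L_a$ of $M$.

The lattice $\mathbf Zv_4+\mathbf Zv_5+\mathbf Zv_6+2M$ contains $\mathfrak pu=\mathcal Of$. Hence it contains the six frame vectors above, and half the sum of any two of the three pairs.

Let $v'\in\prod L_a$ satisfy $G(v')=G(v)$. The isometry $v\mapsto v'$ maps the lattice just described into $L$. So $v'$ is a basis of a lattice $M'\cong\mathsf D_6(2)$ given by three pairs in a frame contained in $L$, and any two of these pairs form a tetrad. If one pair is divided between two columns, then by Lemma 2.6 the other two are divided between the same columns. This leaves two possibilities:

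(a) all six vectors lie in two columns;

(b) the pairs are $\{f_a,\pm\epsilon f_a\}$, for three different columns and a single $\epsilon\in\{\mathbf i,\mathbf j,\mathbf k\}$.

Take $\kappa=\mathbf i+\zeta\mathbf j+\zeta^2\mathbf k$, where $\zeta=e^{2\pi i/3}$. Then $(\kappa\cdot\epsilon)^6=1$ for each $\epsilon$. By Lemma 2.5, $P_\kappa(M')$ is zero in case (a) and positive in case (b). So if (b) occurs for some $v'$, then $\theta_{P_\kappa}\ne0$. If it does not, then every $M'$ is given by a six-element subset of an octad. These lattices are all $Co_0$-equivalent, and $\theta_{P_0}\ne0$ as in the previous case.

*Case $d_4\ge3$.* Fix $a\in\{4,5,6\}$ and write $d=d_a$. Let $t$ be the largest real part of an element of $\alpha_a\mathcal O^\times$, and let $E_a$ be the set of elements where it is attained. If $c_0,\dots,c_3$ are the coordinates of $\alpha_a$, then
$$t=\max\Bigl(\max|c_j|,\ \tfrac12\sum|c_j|\Bigr).$$
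Since $\max|c_j|\cdot\sum|c_j|\ge d$, we have $t^2\ge d/2$. Equality would force two coordinates to vanish and the other two to be equal up to sign. This is impossible, because $d>2$ is squarefree. So $t^2>d/2$.

We claim that the pairs $(u,v)\in\Lambda\times L_a$ with Gram matrix
$$G_a=\begin{pmatrix}4&4t\\4t&4d\end{pmatrix}$$
are exactly the pairs $(u,\beta u)$, with $u$ minimal and $\beta\in E_a$. Indeed, write $v=\alpha_aw$. The projection of $w$ to $\mathbf Hu$ has norm at least $4t^2/d>2$, so the component of $w$ orthogonal to $\mathbf Hu$ has norm less than 2. Subtracting the nearest point of $\mathcal Ou$ from $w$ leaves a vector of norm less than 4. Hence $w\in\mathcal Ou$, which proves the claim.

Next, the quadratic form
$$q_a(\kappa)=\sum_{\beta\in E_a}(\kappa\cdot\beta)^2$$
does not vanish identically on the conic $\sum\kappa_c^2=0$. It is nonzero, because $d$ is not a square. Two elements of $E_a$ make an angle less than $90^\circ$, and hence an angle of $60^\circ$. Since $\mathsf D_4$ does not contain $\mathsf A_4$, we get $|E_a|\le3$. So $q_a$ could be a multiple of $\sum\kappa_c^2$ only if $E_a$ had three elements with orthogonal imaginary parts. But the imaginary parts of two elements have inner product $d/2-t^2<0$.

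Choose $\kappa$ on the conic with $q_4q_5q_6\neq0$. Add up the finitely many coefficients of $\theta_{P_\kappa}$ for which $(v_{a-3},v_a)$ has Gram matrix $G_a$, $a=4,5,6$. By Lemma 2.5 the result is
$$q_4(\kappa)\,q_5(\kappa)\,q_6(\kappa)\sum_{u_1,u_2,u_3\text{ minimal}}\Delta(u)\ne0.\qquad∎$$

**Remark 2.7.** For principal $D$, the first case proves the non-vanishing result of [DSS] without a computer. It agrees with their table of Fourier coefficients, in which the coefficient at $\mathsf E_6(2)$ is nonzero.

## 3 Moduli of sixfolds with a polarization of large degree

To apply Proposition 1.2 2) we count conditions on cusp forms, as in [Ta1], [HS1] and [Sa]. The count is valid for every $g\ge3$.

Let $H_0=\mathbf Z^{2g}$. For an isotropic subspace $I\subset\mathbf Q^{2g}$ of dimension $r$, put
$$\lambda(I)=[I\cap H:I\cap H_0]\,[I\cap H^\#:I\cap H_0],\qquad s=g-\tfrac{r-1}2,$$
where the brackets are generalized indices. Define $\lambda_p$ in the same way over $\mathbf Q_p$, and set
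$$\rho_{r,p}=\int\lambda_p(I)^s\,dI,\qquad\rho_r=\prod_p\rho_{r,p}.$$
Here $dI$ is the $\mathrm{Sp}_{2g}(\mathbf Z_p)$-invariant probability measure on isotropic subspaces of dimension $r$. Finally, with $\xi(j)=\pi^{-j/2}\Gamma(j/2)\zeta(j)$, put
$$\omega_r=\frac{\xi(2)\xi(3)\cdots\xi(r)}{2s\,\xi(2g)\xi(2g-2)\cdots\xi(2g-2r+2)}\left(\frac{4\pi}{(g+1)r}\right)^{rs}.$$

**Proposition 3.1.** *Let $\mathcal N_r$ be a finite set of integral directions of rank $r$. For even $k\to\infty$, the cusp forms with $\operatorname{ord}_NF>k/(g+1)$ for all $N\in\mathcal N_r$ have codimension at most*
$$(\omega_r\rho_r+o(1))\dim S_k(\Gamma).$$
*In particular, $\mathcal A_D$ is of general type if $\sum_{r=1}^g\omega_r\rho_r<1$.*

*Proof:* We write $\mu(\cdot)$ for the generalized index of an arithmetic group in the corresponding group of integral matrices. We use two classical formulas.

First, let $\Gamma'\subset\mathrm{Sp}_{2n}(\mathbf Q)$ be arithmetic with $-1\in\Gamma'$. The spaces of modular forms and of cusp forms of even weight $k$ both have dimension asymptotic to
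$$\mu(\Gamma')\,c_n\,k^{n(n+1)/2},\qquad c_n=2\prod_{j=1}^n\frac{\xi(2j)}{2(2\pi)^j}.\tag{1}$$
If $-1\notin\Gamma'$, this must be halved. (This is Hirzebruch–Mumford proportionality with Siegel's volume; see [Mu1], [Ta1].) Second, Minkowski's volume formula ([Te], §4.4) gives
$$\int\det(T)^{g-r}\,dT=\xi(2)\cdots\xi(r)\,\frac{X^s}{s},\tag{2}$$
where the integral is over the $\mathrm{GL}_r(\mathbf Z)$-classes of positive definite real matrices with $\det T\le X$.

Let $I$ be the image of some $N\in\mathcal N_r$. Move it to a coordinate subspace by an element of $\mathrm{Sp}_{2g}(\mathbf Z)$. Write
$$Z=\begin{pmatrix}\tau&z\\z^t&w\end{pmatrix},\qquad F=\sum_{T>0}\phi_T(\tau,z)\,e^{2\pi i\operatorname{tr}Tw},$$
with $w$ of size $r$. Then $1+N$ translates $w$ by a definite matrix $B$. The map $N$ sends $H/(H\cap I^\perp)$, which is dual to $I\cap H^\#$, into $I\cap H$. Thus
$$\lambda(I)\det B=[I\cap H:NH]\ge1.\tag{3}$$
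By the inequality of means, $\operatorname{tr}TB\le k/(g+1)$ implies
$$\det T\le\lambda(I)\left(\frac{k}{(g+1)r}\right)^r.\tag{4}$$

The stabilizer $\Gamma_I$ has a filtration with four graded pieces. They are the translations $U$ of $w$, the translations $V$ of $z$, the image $\Gamma_h\subset\mathrm{Sp}_{2g-2r}(\mathbf Q)$ of the elements acting trivially on $I$, and the image $\Gamma_\ell\subset\mathrm{GL}(I)$, which contains $-1$. The product of their generalized indices is $\mu(\Gamma_I)$. The matrices $T$ lie in a lattice of density $2^{r(r-1)/2}\mu(U)$, and the vanishing of $\phi_T$ depends only on the $\Gamma_\ell$-class of $T$.

For fixed $\tau$, the function $\phi_T$ lies in a space of theta functions of dimension $\mu(V)\det(2T)^{g-r}$. If $-1\in\Gamma_h$, it lies in an eigenspace of an involution, which has half this dimension up to a bounded error. Call the relevant dimension $\vartheta(T)$. We claim that, uniformly in $T$, the $\phi_T$ lie in a space of dimension at most
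$$(1+o(1))\,\vartheta(T)\dim M_k(\Gamma_h).\tag{5}$$
For $r=g$ the $\phi_T$ are constants and this is clear. Otherwise, choose forms of some weight $b$ defining a finite map of degree $\delta$ from the Satake compactification of $\Gamma_h\backslash\mathfrak H_{g-r}$ onto $\mathbf P^n$, and fix a general point of $\mathbf P^n$. Requiring $\phi_T$ to vanish to order greater than $k/b$ over its $\delta$ preimages imposes at most $\vartheta(T)\,\delta\binom{\lfloor k/b\rfloor+n}{n}$ conditions. This number has the size (5), so it is enough to show that the conditions force $\phi_T=0$.

Restrict $\phi_T$ to a torsion section $z=\tau x+y$, with $x,y$ rational. Up to an exponential factor we get a modular form $f$ of weight $k$ for a subgroup of finite index in $\Gamma_h$ (compare [EZ], Theorem 1.3). Let $\delta'$ be the degree over $\mathbf P^n$ of the corresponding quotient. The norm of $f^b$ is a polynomial of degree $k\delta'$, with multiplicity greater than $k\delta'$ at our point. So $f=0$. Torsion sections are dense, and the claim follows.

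Now sum (5) over the classes of those $T$ whose coefficients must vanish. Since $\mathcal N_r$ is finite, representatives of the $T/k$ lie in a bounded set, so we may estimate the sum by an integral over the region (4). By (1) and (2), the subspace $I$ accounts for at most
$$\Bigl(\tfrac12c_{g-r}\,2^{r(g-r)+r(r-1)/2}\,\frac{\xi(2)\cdots\xi(r)}{s\,((g+1)r)^{rs}}\,\mu(\Gamma_I)\lambda(I)^s+o(1)\Bigr)k^{g(g+1)/2}$$
conditions. The constant in front of $\mu(\Gamma_I)$ equals $\omega_rc_g$. Dividing by $\dim S_k(\Gamma)$, we obtain the bound
$$\omega_r\sum_{I\bmod\Gamma}\frac{\mu(\Gamma_I)}{\mu(\Gamma)}\lambda(I)^s.$$
This sum does not change if $\Gamma$ is replaced by a subgroup of finite index. For a principal congruence subgroup of level $m$, the weights $\mu(\Gamma_I)/\mu(\Gamma)$ are all equal and add up to one. The sum is then an average over $\mathrm{Sp}_{2g}(\mathbf Z/m)$, and equals $\rho_r$.

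The last assertion follows from Proposition 1.2 2). ∎

**Lemma 3.2.**

1) *$\rho_{1,p}\le\sum_{j=\nu_1}^{\nu_g}p^{-\sum_a|\nu_a-j|}$.*

2) *The number $\rho_r$ depends only on the type. It does not change under dualizing, and does not decrease under folding.*

3) *If $\ell$ of the exponents $\nu_a$ equal one and the others vanish, then*
$$\rho_{r,p}\le p^{-r\ell}+p^{-s}+\sum_{a=1}^{\min(r,\ell)}\binom{\ell}{a}_{\!p}\,p^{-a(2g-r-a)/2},$$
*where $\binom{\ell}{a}_p$ is the number of $a$-dimensional subspaces of $\mathbf F_p^\ell$.*

*Proof:* In the local computations, all lattices are tensored with $\mathbf Z_p$.

1) Let $v$ generate $I\cap H$, and let $\langle v,H\rangle=p^j\mathbf Z_p$. Then $\nu_1\le j\le\nu_g$ and $\lambda_p(I)=p^j\|v\|^2$. In polar coordinates, the lines with a given $j$ contribute $p^{gj}/(1-p^{-2g})$ times the volume of the set of their generators $v$. These are primitive vectors of $H\cap p^jH^\#$, a lattice of volume $p^{-gj-\sum|\nu_a-j|}$.

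2) By (3), the region (4) can be described using only $T$, $N$ and the index $[I\cap H:NH]$. By transposition, this index is the same for $H$ and $H^\#$, prime by prime. So the limit $\omega_r\rho_r$ computed in the proof of Proposition 3.1 does not depend on the choice of coordinates, and is not affected by dualizing.

If $H'=H+p^{\nu-1}H^\#$, then $H'^\#=H^\#\cap p^{1-\nu}H$. Multiplication by $p^{\nu-1}$ embeds $(I\cap H^\#)/(I\cap H'^\#)$ in $(I\cap H')/(I\cap H)$. So folding does not decrease $\lambda_p(I)$.

3) The image $K$ of $pH^\#$ in $H_0/pH_0$ is isotropic of dimension $\ell$, and the image of $H$ is $K^\perp$. Let $\bar I$ be the reduction of $I$. Then $\lambda_p(I)=p^{a-b}$, where $a=\dim\bar I\cap K$ and $b=r-\dim\bar I\cap K^\perp$.

Imposing orthogonality to a basis of $K$ one vector at a time, we see that $a=b=0$ has probability at most $p^{-r\ell}$. The subspaces with $a=0<b$ contribute at most $p^{-s}$. A given $a$-dimensional subspace of $K$ lies in $\bar I$ with probability
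$$\prod_{j=0}^{a-1}\frac{p^{r-j}-1}{p^{2g-2j}-1}\le p^{-a(2g-r)+a(a-1)/2}.$$
Multiplying by $\binom{\ell}{a}_pp^{sa}$ and adding gives the claim. ∎

Evaluating the formula for $\omega_r$ gives the following upper bounds.

| $g$ | $\omega_1$ | $\omega_2$ | $\omega_3+\cdots+\omega_g$ |
|---|---|---|---|
| 3 | 78.75 | 139.2 | 8.77 |
| 4 | 80.65 | 91.3 | 7.72 |
| 5 | 51.34 | 18.2 | 0.54 |
| 6 | 22.35 | 1.5 | 0.0076 |

*Proof of Theorem 0.1 2):* Let $g=6$ and $d_1=1$. In Lemma 3.2 1), the terms $a=1$ and $a=6$ together give the factor $p^{-\nu_6}$. Hölder's inequality applied to the other four gives
$$\rho_{1,p}\le p^{-\nu_6}\,\frac{p^4+1}{p^4-1}.$$
Since $\zeta(4)^2/\zeta(8)=7/6$, we get $\omega_1\rho_1<26.1/d_6$.

Let $q$ be the product of the primes which divide some $d_a$ to an odd power. It is the last entry of the reduced type obtained from $D$.

Suppose first that $q=1$ and $d_6>36$. By Proposition 3.1 there is a form $G\ne0$ satisfying the inequalities of Proposition 1.2 2) for all $N\in\mathcal N$ of rank one. The reduced type is principal. So, by Lemma 2.3, the form $F$ of Theorem 2.1 has order at least 2 in all directions, and order greater than 2 in those of higher rank. Proposition 1.2 2) then applies to $F^nG$ for large $n$.

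Now let $q>1$. For $r\ge2$ we bound $\rho_r$ by its value for the reduced type, where $1\le\ell\le3$ at each prime $p\mid q$. For $r\ge3$, Lemma 3.2 3) bounds the local factor by
$$p^{-3}+p^{-7/2}+(p^2+p+1)(p^{-5/2}+p^{-4})+p^{-9/2}.$$
This is less than 1.94 for $p=2$, less than 1.07 for $p=3$, and less than 1 for $p\geq5$. Hence $\sum_{r\ge3}\omega_r\rho_r<0.016$.

For $r=2$ and $p=2$, the bounds for $\ell=1,2,3$ are less than $0.317$, $0.222$ and $0.375$. After multiplication by $p^2$ the bounds decrease with $p$. So
$$\rho_2\le\prod_{p\mid q}\frac3{2p^2}.$$
It remains to check that $\Sigma=\omega_1\rho_1+\omega_2\rho_2\le0.984$.

* If $q\ge3$ and $d_6\ge37$, then $\Sigma\le26.1/37+1.5/6<0.96$.
* If $q=2$, then $d_6$ is an even square or twice a square. For $d_6\ge64$ we get $\Sigma\le26.1/64+1.5\cdot0.375<0.98$.
* If $q=2$ and $36<d_6<64$, then $d_6=50$ and $\rho_{1,5}<0.0402$. For $\ell=1$ we have $\rho_{1,2}\le17/32$ and $\rho_2<0.317$, so $\Sigma<0.96$. For $\ell\ge2$ we have $\rho_{1,2}\le5/16$, so $\Sigma<0.85$.
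* If $d_6=q$ is squarefree, then $\rho_1\le q^{-1}\prod_{p\mid q}(1+p^{-4})$. For $q=23$ this gives $\Sigma<0.98$. For $q\ge26$ we use $\rho_1<1.08/q$ and $\rho_2\le3/(4q)$, and again $\Sigma<0.98$.

This completes the proof. ∎

**Remark 3.3.** The same estimates settle further types with small $d_6$. For instance, $(1,1,1,1,p,p)$ and $(1,1,1,p,p,p)$ give moduli spaces of general type for every prime $p\ge5$.

**Question 3.4.** Is $\mathcal A_6$ the only moduli space of polarized abelian sixfolds which is not of general type? The first case to decide is $D=(1,1,1,1,1,2)$.

## 4 Moduli of $(1,\dots,1,p)$-polarized abelian varieties of dimension three, four and five

In these dimensions the count of Section 3 suffices by itself.

*Proof of Theorem 0.2:* Lemma 3.2 3) with $\ell=1$ gives
$$\rho_r\le p^{-r}+p^{-s}+p^{1-s},\qquad s=g-\tfrac{r-1}2.$$
The right side decreases with $p$, so it is enough to treat the smallest prime in each range. With the values of $\omega_r$ listed above, we get the following upper bounds.

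| $g$ | $p$ | $\omega_1\rho_1$ | $\omega_2\rho_2$ | $\sum_{r\ge3}\omega_r\rho_r$ |
|---|---|---|---|---|
| 3 | 107 | 0.743 | 0.140 | 0.083 |
| 4 | 83 | 0.972 | 0.015 | 0.011 |
| 5 | 53 | 0.969 | 0.007 | 0.001 |

In each row the three bounds add up to less than one, and Proposition 3.1 applies. ∎
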